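\documentclass[11pt]{amsart}

\usepackage{amsmath, amssymb}
\usepackage{amsfonts}
\newcommand{\de}{\partial}
\newcommand{\vol}{\mathrm{Vol}}
\newcommand{\hvol}{\widehat{\mathrm{Vol}}}
\newcommand{\mob}{\mathrm{mob}}
\newcommand{\mc}{\mathrm{mc}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\ve}{\varepsilon}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\sx}{\mathsf{x}}
\newcommand{\sy}{\mathsf{y}}
\newcommand{\sw}{\mathsf{w}}

\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
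\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}
\title{The mobility conjecture in codimension two}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the mobility conjecture for cycles of codimension two on every complex projective variety. In particular a space curve of degree $d$ contains at most $\frac16 d^{3/2}+O(d)$ general points, as predicted by Perrin, and on projective threefolds the mobility of a curve class equals its volume.
\end{abstract}
\maketitle

\section{Introduction}
The mobility conjecture for cycles \cite{Pe,Le,LX} is the following assertion:
\begin{conjecture}\label{conj}
Let $X^n$ be a complex projective variety, $H$ an ample Cartier divisor on $X$, and $0<p<n$. Then
\begin{equation}\label{mobconj}
\mob(H^p)=\vol(H).
\end{equation}
\end{conjecture}
For a numerical class $\gamma$ of cycles of codimension $p$, one lets $\mc(\gamma)$ be the largest $N$ such that $N$ general points of $X$ lie on an effective cycle in $\gamma$, and defines the mobility by
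$$\mob(\gamma)=\limsup_{m\to\infty}\frac{\mc(m\gamma)}{m^{n/p}/n!}.$$
Throughout, a property holds for $N$ general points if the $N$-tuples which have it are Zariski dense in $X^N$. Mobility was suggested in \cite{DELV} and developed by Lehmann \cite{Le}, who showed that it extends continuously to real classes and that it is the usual volume when $p=1$. Complete intersections give the inequality $\geq$ in \eqref{mobconj}, so the conjecture says that asymptotically no other cycles do better.

For curves, this problem is the enumerative counterpart of the orthogonality relation
\begin{equation}\label{ort}
\langle\alpha^{n-1}\rangle\cdot\alpha=\vol(\alpha)
\end{equation}
for divisorial Zariski decompositions of pseudoeffective classes. That relation is due to Boucksom-Demailly-P\u{a}un-Peternell \cite{BDPP} in the real N\'eron-Severi group and to Witt Nystr\"om \cite{WN} for all classes on projective manifolds. On K\"ahler manifolds Tosatti proved it first for classes of volume zero \cite{To}, and recently in general \cite{To2}. It shows that complete intersection curves on modifications of $X$ detect pseudoeffectivity and compute volumes. Pursuing this duality, Xiao \cite{Xi} attached to a pseudoeffective curve class $\gamma$ on a projective manifold the volume
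$$\hvol(\gamma)=\inf_{A\ \mathrm{ample}}\frac{(A\cdot\gamma)^{\frac{n}{n-1}}}{\vol(A)^{\frac{1}{n-1}}}.$$
Lehmann-Xiao \cite{LX} proved that
\begin{equation}\label{lx}
\hvol(\gamma)\leq\mob(\gamma)\leq n!\,\hvol(\gamma),
\end{equation}
and conjectured that the first inequality is an equality. This would do for curves what counting sections does for divisors.

The first case of Conjecture \ref{conj} beyond divisors asks how many general points of $\PP^3$ can lie on a curve of degree $d$. It goes back to Perrin \cite{Pe}, who predicted that complete intersections of two surfaces of the same degree are optimal. For the class $\ell$ of a line, Lehmann \cite{Le} obtained $1\leq\mob(\ell)<3.54$, and he raised the general question. To our knowledge, no case with $p\geq 2$ has been settled.

In this paper we settle codimension two, in all dimensions:
\begin{theorem}\label{main}
Conjecture \ref{conj} holds for $p=2$. More precisely, for each $n\geq 3$ there is a constant $C_n$ with the following property. If $X^n\subset\PP^M$ is a variety of degree $D$, and $N$ general points of $X$ lie on a closed subset of $X$ of pure codimension two and degree at most $\delta$, then
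\begin{equation}\label{bound}
\frac{N}{D}\leq\frac{1}{n!}\left(\frac{\delta}{D}\right)^{\frac n2}+C_n\left(\frac{\delta}{D}\right)^{\frac{n-1}{2}}+1.
\end{equation}
\end{theorem}
A degeneration reduces the proof to $X=\PP^n$. There, as in \cite{Pe}, we bound $N$ by counting first order deformations of the subvariety. We filter these by their order of vanishing along a generic plane section, which consists of $d$ points. By the residue theorem, the leading coefficients fill at most half of the $2d$ normal directions at these points. The new ingredient is an isoperimetric inequality, which shows that the square root of the dimension of the space of leading coefficients drops by about one at each step of the filtration. This is the rate for a complete intersection, and it produces the constant $1/n!$. The inequality is a rank two analogue of the growth estimates for Hilbert functions of plane sections in Castelnuovo-Halphen theory \cite{GP,Ha}.

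Let now $X$ be a smooth projective threefold and $\alpha\in N^1(X)_{\mathbb R}$ a pseudoeffective class. Denote by $d_\alpha(N)$ the infimum of $\alpha\cdot\gamma$ over the classes $\gamma$ such that $N$ general points lie on an irreducible curve in $\gamma$. Theorem \ref{main} has the following consequence:
\begin{corollary}\label{cor}
On a smooth projective threefold, $\mob(\gamma)=\hvol(\gamma)$ for every pseudoeffective curve class $\gamma$. Moreover, for every pseudoeffective $\alpha\in N^1(X)_{\mathbb R}$,
\begin{equation}\label{enum}
\lim_{N\to\infty}\frac{d_\alpha(N)}{(6N)^{2/3}}=\vol(\alpha)^{1/3}.
\end{equation}
\end{corollary}
In \eqref{enum} the upper bound comes from the orthogonality relation \eqref{ort}, and the lower bound from Theorem \ref{main}.

Section \ref{sectiso} contains the isoperimetric inequality, and section \ref{sectmain} the proofs of Theorem \ref{main} and Corollary \ref{cor}. Section \ref{sectrem} discusses sharpness, and the case $p\geq3$, which we do not settle.

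\section{An isoperimetric inequality}\label{sectiso}
In this section $K$ is a field of characteristic zero, $F=K(x,y)$ is an extension of finite degree $d$, and $s=\sqrt d$. We view $(x,y)$ as a closed point $\Gamma$ of the plane over $K$. Let $\sigma$ be the least degree of a nonzero polynomial in $K[\sx,\sy]$ that vanishes at $\Gamma$, and $\tau$ the least degree of one that vanishes there to order at least two. We assume throughout the section that
\begin{equation}\label{girth}
\sigma\geq s-1.
\end{equation}
Let $P_j\subset F$ be the image of the polynomials of degree at most $j$, and put $P=P_1$. Dimensions are over $K$ unless otherwise indicated, and a \emph{line} is a one-dimensional $F$-subspace.

For $r\in\{1,2\}$ and a $K$-subspace $V\subset F^r$, put
$$V^{(j)}=\{v\in F^r\ |\ P_jv\subset V\},$$
so that $(V^{(j)})^{(1)}=V^{(j+1)}$. We call $V$ \emph{$\psi$-small} if $\dim V\leq\psi$ and $\dim(V\cap L)\leq\psi/2$ for every line $L\subset F^r$. When $r=1$ this just means $\dim V\leq\psi/2$. A $d$-small subspace contains no line.

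\begin{proposition}\label{iso}
Let $V\subset F^r$ be $\psi$-small, with $\psi\leq d$, and let $\kappa\geq0$. If $r=2$, assume that $\tau\geq 2\sqrt{\dim V}-\kappa$. Then $V^{(1)}$ is $(\psi-2\sqrt\psi+\kappa+9)$-small.
\end{proposition}

The proof uses vector bundles on $\PP^1_K$, with affine coordinate $t$. We identify $\cO(1)$ with $\cO(\infty)$, so that it is trivialized on the affine line. We fix a closed point $o$ of the affine line with residue field $F$, and regard $F$-vector spaces as skyscraper sheaves at $o$. Part (i) of the next lemma is a variant of the standard slope estimate for Higgs bundles (cf. \cite{Si}).

\begin{lemma}\label{growth}
Let $\cW_1\subset\cW_0$ be vector bundles on $\PP^1_K$ such that $\cW_0/\cW_1$ is a trivial bundle, and put $\rho=\rk\cW_1$. Let $\theta:\cW_1\to\cW_0(1)$ be a morphism such that no nonzero subsheaf $\cS\subset\cW_1$ satisfies $\theta\cS\subset\cS(1)$.
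\begin{itemize}
\item[(i)] We have $\deg\cW_0\leq\rho(\rho+1)/2$.
\item[(ii)] Let $e:\cW_0\to F^2$ be a morphism with $e\circ\theta=xe$ on $\cW_1$, and let $0\leq B\leq d/2$. Assume that $\deg\cW_0\geq 2B$, and that $\deg\cS\leq\deg\cW_0-B$ for every subsheaf $\cS\subset\cW_0$ such that $e(\cS)$ lies in a line. Then $\rho+1\geq2\sqrt{2B}$.
\end{itemize}
\end{lemma}
\begin{proof}
Put $\cW_{i+1}=\theta^{-1}(\cW_i(1))\subset\cW_1$ for $i\geq1$, and $\cQ_i=\cW_i/\cW_{i+1}$ for $i\geq 0$. The $\cW_i$ decrease, and $\theta$ induces injections $\cQ_{i+1}\to\cQ_i(1)$. Hence the $\cQ_i$ are vector bundles whose ranks $c_i$ are nonincreasing. The chain of the $\cW_i$ stabilizes at a $\theta$-stable subsheaf, hence at $0$. Since $\cQ_i\subset\cQ_0(i)$ and $\cQ_0$ is trivial, $\deg\cQ_i\leq ic_i$. As $\sum_{i\geq1}c_i=\rho$, we get
\begin{equation}\label{sum}
\deg\cW_0\leq\sum_{i\geq1}ic_i\leq\frac{\rho(\rho+1)}2,
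\end{equation}
which is (i).

For (ii), let $m\geq1$ be the first positive index with $c_m\leq1$. Put $q=c_1+\dots+c_{m-1}$ and $\ell=\rk\cW_m$, so that $\rho=q+\ell$ and $2m\leq q+2$. Since the $c_i$ are nonincreasing,
$$T:=\deg(\cW_0/\cW_m)\leq\sum_{i=1}^{m-1}ic_i\leq\frac{qm}2.$$
If $\ell=0$, then $2B\leq T\leq\rho(\rho+2)/4$ and we are done. So assume $\ell\geq1$. The nonzero $\cQ_i$ with $i\geq m$ are then $\ell$ line bundles.

Suppose that one of the injections $\cQ_{i+1}\to\cQ_i(1)$ between these line bundles vanishes at $o$. Then $\deg\cQ_{i+1}\leq i+1-d$, and \eqref{sum} improves by $d$. Thus $4B\leq\deg\cW_0+d\leq\rho(\rho+1)/2$, and we are done.

Otherwise, if $\phi$ generates the line bundle $\cW_{m+\ell-1}$ near $o$, then $\phi,\theta\phi,\dots,\theta^{\ell-1}\phi$ is a local basis of $\cW_m$. Hence $e(\cW_m)\subset Fe(\phi)$. Define
$$\cS_k=\cW_m+\theta\cW_m(-1)+\dots+\theta^k\cW_m(-k)\subset\cW_{m-k},\qquad 0\leq k\leq m.$$
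Then $e(\cS_m)\subset Fe(\phi)$ as well. For $k\geq 1$, the sheaf $\cS_k/\cS_{k-1}$ is a quotient of $\cQ_m(-k)$, and the composite $\cQ_m(-k)\to\cS_k/\cS_{k-1}\to\cQ_{m-k}$ is injective. So $\cS_k/\cS_{k-1}\cong\cQ_m(-k)$. With $h=\deg\cQ_m$, the hypothesis applied to $\cS_m$ gives
$$B\leq T-mh+\frac{m(m+1)}2.$$
Also $\deg\cQ_{m+i}\leq h+i$ for $0\leq i<\ell$, so that
$$2B\leq\deg\cW_0\leq T+\ell h+\frac{\ell(\ell-1)}2.$$
Adding $\ell$ times the first inequality to $m$ times the second eliminates $h$, and yields
$$(\ell+2m)B\leq(\ell+m)\Big(T+\frac{\ell m}2\Big)\leq\frac{m(\ell+m)\rho}{2}\leq\frac{(\ell+2m)^2\rho}8.$$
Since $\ell+2m\leq\rho+2$, we conclude that $8B\leq(\rho+1)^2$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{iso}]
If $\psi<16$ there is nothing to prove. So let $\psi\geq16$. Then $\sigma\geq3$, and in particular $\dim P=3$.

For a basis $l_0,l_1,l_2$ of $P$, we may replace $(x,y)$ by $(l_1/l_0,l_2/l_0)$. This multiplies $V^{(1)}$ by $l_0$ and does not change $\sigma$ or $\tau$. Taking a general basis, we may assume that $F=K(y)$, and that $\dim(V^{(1)}+yV^{(1)})$ is the largest dimension of a space $lV^{(1)}+l'V^{(1)}$ with $l,l'\in P$, even after an extension of scalars. We take $o$ to be the point $t=y$.

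\smallskip\noindent\emph{Step 1: a pencil of bundle maps.}
For $i=0,1$ define $\cG_i$ by
$$0\to V^{(i+1)}\otimes\cO(-\infty)\xrightarrow{\ y-t\ }V^{(i)}\otimes\cO\to\cG_i\to0.$$
The first map is injective on every geometric fibre. At $\infty$ it is the inclusion, up to sign. A kernel at another point would make the $y$-stable subspace $\bigcap_jy^{-j}V^{(i+1)}$ nonzero, and then $V$ would contain a line. So $\cG_i$ is a vector bundle. Put $\cB=\cG_0$ and $\cA=\cG_1(\infty)$, and write $A=\dim V^{(1)}$. Then
\begin{equation}\label{rank}
\rk\cB=\dim V-A,\qquad\deg\cA=\deg\cB=A,
\end{equation}
and both $H^0(\cA(-\infty))$ and $H^0(\cB(-\infty))$ are naturally $V^{(1)}$.

The inclusion $V^{(1)}\subset V$ induces a map $\cG_1\to\cG_0$ which vanishes at $\infty$, and thus a map $\iota:\cA\to\cB$. Multiplication by $x$ induces $\xi:\cA\to\cB(1)$. Setting $t=y$ gives $e:\cB\to F^r$, with
$$e\circ\xi=x\,e\circ\iota.$$
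On $H^0(\cB(-\infty))$ and $H^0(\cA(-\infty))$, the maps $e$ and $e\iota$ are the inclusion of $V^{(1)}$ in $F^r$. By Riemann-Roch, every subsheaf $\cS\subset\cB$ satisfies
\begin{equation}\label{sub}
\deg\cS\leq h^0(\cS(-1))\leq\dim(V^{(1)}\cap e(\cS)),
\end{equation}
and the same holds for $\cS\subset\cA$, with $e\iota$ in place of $e$. Note that $e(\cS)$ is an $F$-subspace.

The image of $\iota$ is generated by the global sections $V^{(1)}+yV^{(1)}$, so its cokernel is the trivial bundle with fibre $V/(V^{(1)}+yV^{(1)})$. By \eqref{rank} the kernel of $\iota$ has degree zero, and by \eqref{sub} it has no summand of positive degree. So the kernel is trivial too.

At the generic point of $\PP^1_K$, the cokernel of a member $\xi-\lambda\iota$ of the pencil is the quotient of $V$ by $(x-\lambda)V^{(1)}+(y-t)V^{(1)}$, with scalars extended. By our choice of coordinates, $\iota$ has maximal rank in this pencil. By Kronecker's normal form \cite[Chapter XII]{Ga}, the pencil $(\iota,\xi)$ over $K(t)$ is a direct sum of three pencils. In the first all nonzero members are surjective, the second is square and generically invertible, and in the third all nonzero members are injective. Since $\iota$ has maximal rank, it is invertible on the second summand.

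Saturating the first summand, and the sum of the first two, we obtain subbundles
$$\cA_1\subset\cA_2\subset\cA,\qquad\cB_1\subset\cB_2\subset\cB,$$
compatible with $\iota$ and $\xi$. For $i=1,2$ the map $\cA/\cA_i\to\cB/\cB_i$ induced by $\iota$ is injective. So $\ker\iota\subset\cA_1$, and the torsion sheaf $\cB_i/\iota\cA_i$ injects into $\operatorname{coker}\iota$, hence vanishes. It follows that $\iota$ induces
\begin{itemize}
\item a surjection $\cA_1\to\cB_1$ whose kernel is a trivial bundle,
\item an isomorphism $\cA_2/\cA_1\to\cB_2/\cB_1$,
\item an injection $\cA/\cA_2\to\cB/\cB_2$ whose cokernel is a trivial bundle.
\end{itemize}
Let $\rho_1,\rho_2,\rho_3$ be the ranks of $\cB_1,\cB_2/\cB_1,\cB/\cB_2$, and put $r_i=\dim_Fe(\cB_i)$ for $i=1,2$.

\smallskip\noindent\emph{Step 2: the middle piece.}
Consider $\theta=\xi\iota^{-1}:\cB_2/\cB_1\to(\cB_2/\cB_1)(1)$. Its characteristic polynomial $\det(\sx-\theta(t))$ has total degree $\rho_2$ in $(\sx,t)$. The fibre of $\cB_2/\cB_1$ at $o$ has the quotient $e(\cB_2)/e(\cB_1)$, on which $\theta$ acts as $x$. So the matrix $\sx-\theta(t)$ has corank at least $r_2-r_1$ at $\Gamma$, and its determinant vanishes there at least to this order. Therefore
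\begin{equation}\label{middle}
\rho_2\geq\sigma\ \text{ if }r_2-r_1=1,\qquad\rho_2\geq\tau\ \text{ if }r_2-r_1=2.
\end{equation}

\smallskip\noindent\emph{Step 3: the first piece.}
We claim that
\begin{equation}\label{first}
\rho_1\geq s-\tfrac12\ \text{ if }r_1=1,\qquad\rho_1\geq2s-1\ \text{ if }r_1=2.
\end{equation}
Let $\cB'=\cB_1\cap\ker e$ and $\cA'=\iota^{-1}\cB'\subset\cA_1$. Then $\xi\cA'\subset\cB'(1)$, and $\iota:\cA'\to\cB'$ is surjective with kernel a trivial bundle. We apply Lemma \ref{growth} to the dual bundles
$$\cW_0=\cA'^*,\qquad\cW_1=\iota^*\cB'^*,\qquad\theta=\xi^*(\iota^*)^{-1}.$$
No nonzero subsheaf is $\theta$-stable, since all nonzero members of the transposed pencil are injective. We have $\rk\cW_1=\rho_1$ and $\deg\cW_0=r_1d-\deg\cA_1$. If $r_1=1$, then $\deg\cA_1\leq d/2$ by \eqref{sub}, and Lemma \ref{growth}(i) gives the claim.

If $r_1=2$, then $\deg\cW_0\geq d$ by \eqref{sub}. Let $e'$ be the projection of $\cW_0$ onto $\cA'^*/\cA_1^*\cong F^2$. If $\tilde x$ is a lift of $x$ to the local ring at $o$, then $\xi-\tilde x\iota$ maps $\cA_1$ into $\cB'$ near $o$. Dualizing, we see that $e'\circ\theta=xe'$. The preimages of lines under $e'$ are the bundles $\cA_L^*$, where $\cA_L=\cA_1\cap(e\iota)^{-1}(L)$ and $L\subset F^2$ is a line. For $\cS\subset\cA_L^*$, Serre duality, Riemann-Roch and \eqref{sub} give
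$$\deg\cS\leq h^0(\cA_L^*(-1))=\deg\cA_L^*+h^0(\cA_L(-1))\leq(\deg\cW_0-d)+\frac d2.$$
So Lemma \ref{growth}(ii) applies with $B=d/2$, and \eqref{first} is proved.

\smallskip\noindent\emph{Step 4: the last piece, and conclusion.}
Lemma \ref{growth} also applies to $\cW_0=\cB/\cB_2$, $\cW_1=\iota(\cA/\cA_2)$ and $\theta=\xi\iota^{-1}$. Part (i) gives
\begin{equation}\label{last}
\rho_3\geq\sqrt{2(A-\deg\cB_2)}-\tfrac12.
\end{equation}

Suppose $r=1$. We may assume $2A>\psi-2\sqrt\psi$, so that $\sqrt{2A}\geq\sqrt\psi-2$. If $r_2=0$, then $\deg\cB_2\leq0$ by \eqref{sub}, and \eqref{last} gives $\rho_3\geq\sqrt\psi-5/2$. If $r_2=1$, then \eqref{girth}, \eqref{middle} and \eqref{first} give $\rho_1+\rho_2\geq s-1$. In both cases $\rk\cB\geq\sqrt\psi-5/2$, and \eqref{rank} shows that $2A\leq\psi-2\sqrt\psi+5$.

Suppose $r=2$. Since $V^{(1)}\cap L=(V\cap L)^{(1)}$, the case $r=1$ gives the required bound on intersections with lines. By \eqref{rank} it remains to show that
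\begin{equation}\label{goal}
\rk\cB\geq2\sqrt\psi-\kappa-9,
\end{equation}
and we may assume $A>\psi-2\sqrt\psi$. Put $B=\psi/2-2\sqrt\psi$. Then
$$0\leq B\leq d/2,\qquad A\geq2B,\qquad A-\psi/2\geq B,\qquad\sqrt{2B}\geq\sqrt\psi-4.$$

If $r_2=0$, then $e$ factors through $\cW_0=\cB/\cB_2$, and $\deg\cW_0\geq A$. If $\cS\subset\cW_0$ maps into a line, its preimage in $\cB$ has degree at most $\psi/2$ by \eqref{sub}, so $\deg\cW_0-\deg\cS\geq B$. Lemma \ref{growth}(ii) gives $\rho_3\geq2\sqrt\psi-9$.

If $r_2=1$, then $\deg\cB_2\leq\psi/2$, and \eqref{last} gives $\rho_3\geq\sqrt\psi-9/2$. As before, $\rho_1+\rho_2\geq s-1$.

If $r_2=2$ and $r_1\geq1$, then \eqref{girth}, \eqref{middle} and \eqref{first} give $\rho_1+\rho_2\geq2s-3/2$. Finally, if $r_2=2$ and $r_1=0$, then
$$\rho_2\geq\tau\geq2\sqrt A-\kappa\geq2\sqrt\psi-4-\kappa.$$
Thus \eqref{goal} holds in every case.
\end{proof}

\begin{corollary}\label{decay}
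Let $V\subset F^r$ be $d$-small, and if $r=2$ assume that $\tau\geq2\sqrt{\dim V}-\kappa$, with $\kappa\geq 0$. There is a constant $C$, depending only on $\kappa$ (absolute if $r=1$), such that
$$\dim V^{(j)}\leq\frac r2\max(s-j,0)^2+Cs\quad\text{for all }j\geq0,$$
and $V^{(j)}=0$ for $j\geq Cs$.
\end{corollary}
\begin{proof}
Put $\psi_j=(s-j)^2+(\kappa+9)j$, with $\kappa=0$ if $r=1$. Suppose that $V^{(j)}$ is $\psi_j$-small and $j\leq s$. It is then $\psi$-small for $\psi=\min(\psi_j,d)\geq(s-j)^2$, and
$$\psi-2\sqrt\psi+\kappa+9\leq\psi_j-2(s-j)+\kappa+9\leq\psi_{j+1}.$$
By Proposition \ref{iso} and induction, $V^{(j)}$ is $\psi_j$-small for all $j\leq s$. In particular $\dim V^{(\lfloor s\rfloor)}=O(s)$. If $V^{(j+1)}=V^{(j)}$, this space is an $F$-subspace of $V$, hence zero. So the dimensions decrease strictly until they vanish, and both assertions follow.
\end{proof}

\section{The main theorem}\label{sectmain}
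We now prove Theorem \ref{main} and Corollary \ref{cor}. Implied constants depend only on $n$. The heart of the matter is the following special case.

\begin{proposition}\label{pn}
Let $n\geq 3$. If $N$ general points of $\PP^n$ lie on an irreducible subvariety of codimension two and degree $d=s^2$, then
$$N\leq\frac{s^n}{n!}+O(s^{n-1}).$$
\end{proposition}

We first set up the notation for its proof. Stratifying the Chow variety, we find a flat family of such subvarieties, over an irreducible base, whose $N$-fold fibre product dominates $(\PP^n)^N$. Let $k$ be the function field of the base and $Y\subset\PP^n_k$ the generic fibre, which is geometrically integral. Choose general affine coordinates $x,y,w_1,\dots,w_{n-2}$ on $\PP^n$, so that $w=(w_i)$ is a transcendence basis of $k(Y)$ over $k$. Every $\mathbb C$-derivation $\eta$ of $k$ extends uniquely to $k(Y)$ with $\eta w=0$. The vectors
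$$\nu(\eta)=(\eta x,\eta y)\in k(Y)^2$$
form a finite-dimensional $k$-space $W$, the space of normal vector fields of the family.

By dominance, the $nN$ coordinates of the $N$ points are algebraically independent over $\mathbb C$ in the field $k'=k(Y^N)$. So there are derivations of $k'$ which kill all the $w$-coordinates and take arbitrary values on the $2N$ others. This means that the evaluation map $W\otimes_kk'\to(k'^2)^N$ is surjective. Consequently
\begin{equation}\label{count}
\dim_kW\geq2N,\qquad\dim_kW/(W\cap L_0)\geq N,
\end{equation}
for every one-dimensional $k(Y)$-subspace $L_0\subset k(Y)^2$.

Next we take a generic plane section. Let $K=k(a,b,c)$, where $a,b,c$ are $(n-2)$-tuples of indeterminates, and put
$$u_i=w_i-a_ix-b_iy-c_i.$$
The plane $\{u=0\}$ meets $Y_K$ transversally in one closed point $\Gamma$ of degree $d$. Its residue field is $F=k(Y)(a,b)$, in which $K$ is embedded by $c=w-ax-by$, and $F=K(x,y)$. We use the notation $P_j,\sigma,\tau$ of section \ref{sectiso} for this extension. The local ring of $Y_K$ at $\Gamma$ is $R=F[u]_{(u)}$. We write $\de_{a_i},\de_{b_i}$ for the partial derivatives of $F$ over $k(Y)$.

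Let $U\subset k(Y)^r$ be any finite-dimensional $k$-space. We view $U_K=U\otimes_kK$ inside $R^r$, and let $U^j\subset U_K$ be the subspace of elements of order at least $j$ in $u$. The degree $j$ term of such an element is a form in $u$ with coefficients in $F^r$. Let $V_j(U)\subset F^r$ be the $K$-span of all these coefficients. In particular $V_0(U)$ is the $K$-span of $U$ in $F^r$.

\begin{lemma}\label{lead}
We have
\begin{equation}\label{dim}
\dim_kU\leq\sum_{j\geq0}\binom{j+n-3}{n-3}\dim V_j(U).
\end{equation}
Moreover $PV_{j+1}(U)\subset V_j(U)$ for all $j\geq 0$, and $\de V_0(U)\subset PV_0(U)$ for every $\de\in\{\de_{a_i},\de_{b_i}\}$.
\end{lemma}
\begin{proof}
The space $U^j/U^{j+1}$ embeds into the forms of degree $j$ in $n-2$ variables with coefficients in $V_j(U)$, and $\bigcap U^j=0$. This gives \eqref{dim}.

The partial derivatives $D_{a_i},D_{b_i},D_{c_i}$ of $k(Y)(a,b,c)$ over $k(Y)$ preserve $U_K$. In the variables $a,b,u$ they read
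\begin{equation}\label{ders}
D_{c_i}=-\de_{u_i},\qquad D_{a_i}=\de_{a_i}-x\de_{u_i},\qquad D_{b_i}=\de_{b_i}-y\de_{u_i}.
\end{equation}
Applied to an element of $U^{j+1}$ whose term of degree $j+1$ is $\Phi$, they give elements of $U^j$ whose terms of degree $j$ are $-\de_{u_i}\Phi$, $-x\de_{u_i}\Phi$ and $-y\de_{u_i}\Phi$. Hence $PV_{j+1}(U)\subset V_j(U)$. The last assertion follows by setting $u=0$ in $\de_{a_i}=D_{a_i}-xD_{c_i}$ and $\de_{b_i}=D_{b_i}-yD_{c_i}$.
\end{proof}

From now on $V_j=V_j(W)\subset F^2$. The next lemma is a form of Abel's theorem.

\begin{lemma}\label{abel}
There is $J\in F^*$ such that the nondegenerate alternating form
$$\Omega(v,v')=\Tr_{F/K}\big(J\det(v,v')\big)$$
on $F^2$ vanishes on $V_3\times V_0$. In particular $\dim V_3\leq d$.
\end{lemma}
\begin{proof}
Let $f:\tilde Y\to Y\subset\PP^n_k$ be a resolution. A derivation $\eta$ of $k$ lifts locally to $\cO_{\tilde Y}$. A lift defines a local section of $f^*T_{\PP^n}$, which is well defined modulo $df(T_{\tilde Y})$. Wedging two such sections with $\Lambda^{n-2}df$ gives a global section of $K_{\tilde Y}\otimes f^*\cO(n+1)$. Computing it at the generic point, we find that for $\omega,\omega'\in W$ the form
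$$\det(\omega,\omega')\,dw_1\wedge\dots\wedge dw_{n-2}$$
on $\tilde Y$ has polar divisor at most $(n+1)f^*H_\infty$, where $H_\infty$ is the hyperplane at infinity. By linearity the same holds on $\tilde Y_K$ for $\omega,\omega'\in W_K$.

Let $\beta$ be a multi-index with $|\beta|=3$, and divide this form by $\prod u_i^{\beta_i+1}$, a polynomial of degree $n+1$. The result has poles only along the pullbacks of the hyperplanes $\{u_i=0\}$, and these meet exactly in $\Gamma$. By the global residue theorem \cite[Chapter 5, \S1]{GH}, which is an algebraic statement valid over $\overline K$, its residues at the $d$ geometric points of $\Gamma$ add up to zero.

Let $J$ be the value at $\Gamma$ of the unit $dw/du$, the ratio of the two top-degree forms on $Y_K$. If $\omega\in W^3$ has coefficient $v$ at $u^\beta$, and $\omega'$ has value $v'$ at $\Gamma$, these residues are the conjugates of $J\det(v,v')$. So $\Omega(v,v')=0$. Since $V_3\subset V_0$, the space $V_3$ is isotropic.
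\end{proof}

We now check the hypotheses of section \ref{sectiso} on $\sigma$ and $\tau$. The first is the classical lifting theorem of Roth and Laudal \cite{La}, whose short proof we include.

\begin{lemma}\label{lift}
If $\sigma(\sigma+1)<d$, then $Y$ lies on a hypersurface of degree $\sigma$.
\end{lemma}
\begin{proof}
Let $g\in K[\sx,\sy]$ have degree $\sigma$ and vanish at $\Gamma$. By minimality it is irreducible, and we may rescale it to be an irreducible element of $k[a,b,c,\sx,\sy]$. Substituting $c=\sw-a\sx-b\sy$ turns $g$ into a polynomial $G(a,b,\sx,\sy,\sw)$, and $G(a,b,x,y,w)=0$ in $k(Y)(a,b)$. So $\de G/\de a_i$ also vanishes at $(a,b,x,y,w)$.

In the original variables this derivative is $D_{a_i}g-\sx D_{c_i}g$. It has degree at most $\sigma+1$ in $(\sx,\sy)$ and vanishes at $\Gamma$. By B\'ezout's theorem and Gauss's lemma, it is divisible by $g$. Thus $G$ divides $\de G/\de a_i$, which must therefore be zero. The same holds for the $b_i$. Hence $G\in k[\sx,\sy,\sw]$ defines a hypersurface containing $Y$. Its generic plane section is $\{g=0\}$, so its degree is $\sigma$.
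\end{proof}

\begin{lemma}\label{double}
If $\sigma(\sigma+1)\geq d$, then $\tau\geq2\sqrt{\dim V_4}-\kappa$ for an absolute constant $\kappa$.
\end{lemma}
\begin{proof}
Note that \eqref{girth} holds, and that $\dim V_4\leq d$ by Lemma \ref{abel}. So we may assume $\tau<2s-2$, and then $\tau<2\sigma$. Let $g\in K[\sx,\sy]$ have degree $\tau$ and be singular at $\Gamma$. Its partial derivatives vanish at $\Gamma$, so $\tau\geq\sigma+1\geq s$. No multiple component of $g$ passes through $\Gamma$, since $\tau<2\sigma$. So $\Gamma$ is an isolated singular point of $\{g=0\}$.

Let $I$ be the space of polynomials of degree at most $\tau$ that vanish at $\Gamma$. We claim that
\begin{equation}\label{VI}
\dim V_0\leq\dim I.
\end{equation}
Let $\mathcal D=\mathrm{Der}_{\mathbb C}(k)\otimes_kK$ be the space of $\mathbb C$-derivations of $K$ that kill $a,b,c$. By linearity $\nu$ extends to a surjection $\mathcal D\to V_0$. For $\eta\in\mathcal D$, let $\eta g$ be obtained by differentiating the coefficients of $g$, and let $\tilde\eta$ be the unique extension of $\eta$ to $F$. Applying $\tilde\eta$ to $g(x,y)=0$, and using that $g$ is singular at $\Gamma$, we get $\eta g\in I$.

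Suppose that $\eta g=0$. The coordinates $x,y$ of an isolated singular point are algebraic over the field generated by the coefficients of $g$, so $\tilde\eta x=\tilde\eta y=0$. Then $\tilde\eta$ also kills $w=ax+by+c$. It therefore coincides with the derivation used to define $\nu(\eta)$, because the two agree on $k(w,a,b)$. So $\nu(\eta)=0$, and \eqref{VI} follows.

To estimate $\dim I$, let $\sigma_0\leq\sigma$ be the least positive integer with $\sigma_0(\sigma_0+1)\geq d$, so that $\sigma_0<s+1$. Then $\dim P_{\sigma_0-1}=\sigma_0(\sigma_0+1)/2\geq d/2$. Hence the orthogonal complement $Z=P_{\sigma_0-1}^\perp\subset F$ for the trace form is $d$-small. We have $P_\tau^\perp=Z^{(j)}$ with $j=\tau-\sigma_0+1\geq\tau-s$. Corollary \ref{decay} with $r=1$ gives
$$d-\dim P_\tau\leq\tfrac12(2s-\tau)^2+O(s).$$
Since $s\leq\tau\leq2s$, we obtain
$$\dim I=\binom{\tau+2}2-\dim P_\tau\leq(\tau-s)^2+O(s)\leq\frac{\tau^2}4+O(\tau),$$
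with absolute constants. Together with \eqref{VI} and $V_4\subset V_0$, this proves the lemma.
\end{proof}

\begin{proof}[Proof of Proposition \ref{pn}]
If $\sigma(\sigma+1)<d$, then by Lemma \ref{lift} $N$ general points lie on a hypersurface of degree $\sigma<s$. So $N<\binom{\sigma+n}n$, and we are done. Assume from now on that $\sigma(\sigma+1)\geq d$, so that \eqref{girth} holds. We will use that, for fixed $C$,
\begin{equation}\label{beta}
\sum_{0\leq j\leq Cs}\binom{j+n+1}{n-3}\Big(\frac12\max(s-j,0)^2+Cs\Big)\leq\frac{s^n}{n!}+O(s^{n-1}).
\end{equation}
This follows by comparison with $\int_0^s\frac{j^{n-3}}{(n-3)!}\frac{(s-j)^2}2dj=\frac{s^n}{n!}$.

Suppose first that $\dim(V_4\cap L)\leq d/2$ for every line $L\subset F^2$. By Lemmas \ref{abel} and \ref{double}, Corollary \ref{decay} applies to $V_4$. By Lemma \ref{lead} we have $V_{4+j}\subset V_4^{(j)}$, while trivially $\dim V_j\leq2d$ for $j<4$. So \eqref{count}, \eqref{dim} and \eqref{beta} give
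$$2N\leq\dim_kW\leq\frac{2s^n}{n!}+O(s^{n-1}).$$

Suppose instead that $\dim(V_4\cap L)>d/2$ for some line $L=Fv$. Let $\de$ be one of the $\de_{a_i},\de_{b_i}$, and let $\phi v,\phi'v\in V_4$, with $\phi,\phi'\in F$. By Lemma \ref{lead} we have $\de(\phi'v)\in PV_0$ and $P\phi v\subset V_3$. So Lemma \ref{abel} gives
$$0=\Omega\big(\phi v,\de(\phi'v)\big)=\Tr_{F/K}\big(J\det(v,\de v)\,\phi\phi'\big).$$
If $\det(v,\de v)$ were nonzero, the right side would be a nondegenerate symmetric form on $F$ with an isotropic subspace of dimension greater than $d/2$. This is impossible. Hence all the $\de_{a_i},\de_{b_i}$ kill the slope of $L$, which means that $L=L_0\otimes F$ for a one-dimensional subspace $L_0\subset k(Y)^2$.

Let $U$ be the image of $W$ in $k(Y)^2/L_0\cong k(Y)$. Then $V_0(U)$ is the image of $V_0$ in $F^2/L$. It annihilates $V_4\cap L$ under the perfect pairing $L\times(F^2/L)\to K$ induced by $\Omega$. So $\dim V_0(U)<d/2$, and Corollary \ref{decay} with $r=1$ applies to $V_0(U)$. Since $V_j(U)\subset V_0(U)^{(j)}$, we conclude from \eqref{count}, \eqref{dim} and \eqref{beta} that
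$$N\leq\dim_kU\leq\frac{s^n}{n!}+O(s^{n-1}).\qedhere$$
\end{proof}

The passage from $\PP^n$ to other varieties works in any codimension.

\begin{lemma}\label{degen}
Let $X^n\subset\PP^M$ be a variety of degree $D$. Suppose that $N\geq D$ general points of $X$ lie on a closed subset of pure codimension $p$ and degree at most $\delta$. Then $\lfloor N/D\rfloor$ general points of $\PP^n$ lie on a closed subset of pure codimension $p$ and degree at most $\delta/D$.
\end{lemma}
\begin{proof}
Since Chow varieties are projective, \emph{every} $N$-tuple of points of $X$ lies on such a subset. Choose homogeneous coordinates so that $\{z_1=\dots=z_n=0\}$ meets $X$ transversally in smooth points $q_1,\dots,q_D$, at which $z_0\neq0$. The functions $z_1/z_0,\dots,z_n/z_0$ are local coordinates on $X$ at each $q_i$. Let
$$\Pi_\infty=\{z_0=z_{n+1}=\dots=z_M=0\},$$
and let $\Pi_i\cong\PP^n$ be the span of $q_i$ and $\Pi_\infty$. Any two of the $\Pi_i$ meet exactly in $\Pi_\infty$. Let $g_t$ be the automorphism of $\PP^M$ which multiplies $z_1,\dots,z_n$ by $1/t$. If $g_t(q_t)$ converges to a point outside $\Pi_\infty$ along a sequence $t\to0$, with $q_t\in X$, then $q_t$ converges to some $q_i$. So all limit points of $g_t(X)$ lie in $\bigcup\Pi_i$.

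Fix any points $\zeta_1,\dots,\zeta_{\lfloor N/D\rfloor}\in\mathbb C^n$. For small $t$, let $Z_t\subset X$ be a subset as in the statement which contains, near each $q_i$, the points with local coordinates $t\zeta_l$. Along a sequence $t\to0$, the cycles $g_t(Z_t)$ converge to a cycle of degree at most $\delta$ supported on $\bigcup\Pi_i$. In each $\Pi_i\setminus\Pi_\infty\cong\mathbb C^n$, its support contains all the $\zeta_l$. A component not contained in $\Pi_\infty$ lies in exactly one $\Pi_i$. So for some $i$ the components of this kind in $\Pi_i$ have total degree at most $\delta/D$, and they contain all the $\zeta_l$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Put $\varphi(d)=d^{n/2}/n!+C_nd^{(n-1)/2}$, with $C_n$ the constant in Proposition \ref{pn}. Suppose that $N$ general points of $\PP^n$ lie on a subset of pure codimension two and degree at most $d$. If the points are sufficiently general, Proposition \ref{pn} shows that a component of degree $d_i$ contains at most $\varphi(d_i)$ of them. Since $\varphi$ is increasing and superadditive, $N\leq\varphi(d)$. Now Lemma \ref{degen} gives \eqref{bound}.

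Embedding $X$ by a multiple of an ample divisor $A$, and applying \eqref{bound} to cycles in $m\gamma$ as $m\to\infty$, we obtain
\begin{equation}\label{upper}
\mob(\gamma)\leq\frac{(A^{n-2}\cdot\gamma)^{n/2}}{(A^n)^{(n-2)/2}}
\end{equation}
for every integral pseudoeffective class $\gamma$ of codimension two. In particular $\mob(H^2)\leq H^n$.

The reverse inequality is known \cite{Le}, and we recall the reason, for any $p$. Embed $X$ by $|mH|$, with $m$ large. A general linear space of codimension $p$ cuts $X$ in an irreducible subvariety of class $m^pH^p$ which spans it. So this linear space is spanned by $h^0(mH)-p$ points of $X$. All nearby tuples of points then span a linear space which cuts $X$ in codimension $p$. Thus
\begin{equation}\label{ci}
\mc(m^pH^p)\geq h^0(mH)-p=\frac{m^nH^n}{n!}+O(m^{n-1}),
\end{equation}
and $\mob(H^p)\geq H^n$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
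By continuity and homogeneity of $\mob$ \cite{Le}, inequality \eqref{upper} holds for real classes $\gamma$ and $A$. For $n=3$ it says that $\mob(\gamma)\leq\hvol(\gamma)$. The opposite inequality is the first part of \eqref{lx}.

To prove \eqref{enum}, assume first that $\alpha$ is big, and fix $\ve>0$. By Fujita approximation and the orthogonality estimate \cite[Theorem 4.1]{BDPP}, there are a smooth modification $\mu:\tilde X\to X$ and a numerical decomposition $\mu^*\alpha=A+E$, with $A$ an ample $\mathbb Q$-divisor and $E$ an effective $\mathbb R$-divisor, such that
$$\vol(\alpha)-\ve\leq A^3\leq\vol(\alpha),\qquad A^2\cdot E\leq\ve.$$
The strict transform of an irreducible curve of class $\gamma$ through a general point is not contained in $E$, so its $A$-degree is at most $\alpha\cdot\gamma$. Applying \eqref{bound} on $\tilde X$, embedded by a multiple of $A$, we get
$$\liminf_{N\to\infty}\frac{d_\alpha(N)}{(6N)^{2/3}}\geq(A^3)^{1/3}.$$
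On the other hand, for $m$ large and divisible, the images in $X$ of the irreducible complete intersections of two divisors in $|mA|$ have $\alpha$-degree $m^2(A^3+A^2\cdot E)$. As in \eqref{ci}, they pass through $m^3A^3/6+O(m^2)$ general points. Hence
$$\limsup_{N\to\infty}\frac{d_\alpha(N)}{(6N)^{2/3}}\leq\frac{A^3+\ve}{(A^3)^{2/3}}.$$
Letting $\ve\to0$ proves \eqref{enum} for big classes. If $\vol(\alpha)=0$, we use that $0\leq d_\alpha(N)\leq d_{\alpha+\ve H}(N)$ for $H$ ample, and that $\vol(\alpha+\ve H)\to0$.
\end{proof}

\section{Further Remarks}\label{sectrem}
We end with some comments on the sharpness of Theorem \ref{main} and on what remains of Conjecture \ref{conj}.

\begin{remark}
The order of the error term in \eqref{bound} is optimal. Indeed, complete intersections of two hypersurfaces of degree $s$ in $\PP^n$ pass through
$$\binom{s+n}n-2=\frac{s^n}{n!}+\frac{(n+1)s^{n-1}}{2(n-1)!}+O(s^{n-2})$$
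general points. Our argument does not show that this is the exact maximum in degree $s^2$.
\end{remark}

In higher codimension, the conjecture reduces to a single case for each $n$ and $p$.

\begin{proposition}
Fix $0<p<n$. If Conjecture \ref{conj} holds for the hyperplane class on $\PP^n$, then it holds for every ample divisor on every projective variety of dimension $n$.
\end{proposition}
\begin{proof}
The hypothesis says that subsets of $\PP^n$ of pure codimension $p$ and degree at most $d$ pass through at most $(1+o(1))d^{n/p}/n!$ general points. Embed $X$ by a very ample multiple $lH$, so that its degree is $D=l^nH^n$. A cycle in $mH^p$ has degree $mD/l^p$. By Lemma \ref{degen},
$$\mc(mH^p)\leq(1+o(1))\,D\,\frac{(m/l^p)^{n/p}}{n!}=(1+o(1))\frac{m^{n/p}H^n}{n!}.$$
The reverse inequality for $\mob(H^p)$ follows from \eqref{ci}.
\end{proof}

\begin{remark}
We have not proved Conjecture \ref{conj} for any $p\geq3$. In particular we do not obtain $\mob=\hvol$ for curves on manifolds of dimension at least four. Lemma \ref{lead} extends to any codimension, but the residue theorem then gives the vanishing of a $p$-linear form. This does not bound $\dim V_j$ as sharply as the isotropy in Lemma \ref{abel}. One would also need a version of Proposition \ref{iso} for points in $\PP^p$.
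\end{remark}

\begin{thebibliography}{99}
\bibitem{BDPP} S. Boucksom, J.-P. Demailly, M. P\u{a}un, T. Peternell, \emph{The pseudo-effective cone of a compact K\"ahler manifold and varieties of negative Kodaira dimension}, J. Algebraic Geom. \textbf{22} (2013), 201--248.
\bibitem{DELV} O. Debarre, L. Ein, R. Lazarsfeld, C. Voisin, \emph{Pseudoeffective and nef classes on abelian varieties}, Compos. Math. \textbf{147} (2011), 1793--1818.
\bibitem{Ga} F.R. Gantmacher, \emph{The theory of matrices, Vol. 2}, Chelsea, 1959.
\bibitem{GH} P. Griffiths, J. Harris, \emph{Principles of algebraic geometry}, Wiley, 1978.
\bibitem{GP} L. Gruson, C. Peskine, \emph{Genre des courbes de l'espace projectif}, in Algebraic geometry (Troms\o, 1977), Lecture Notes in Math. 687, Springer, 1978.
\bibitem{Ha} J. Harris, \emph{The genus of space curves}, Math. Ann. \textbf{249} (1980), 191--204.
\bibitem{La} O.A. Laudal, \emph{A generalized trisecant lemma}, in Algebraic geometry (Troms\o, 1977), Lecture Notes in Math. 687, Springer, 1978.
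\bibitem{Le} B. Lehmann, \emph{Volume-type functions for numerical cycle classes}, Duke Math. J. \textbf{165} (2016), 3147--3187.
\bibitem{LX} B. Lehmann, J. Xiao, \emph{Positivity functions for curves on algebraic varieties}, Algebra Number Theory \textbf{13} (2019), 1243--1279.
\bibitem{Pe} D. Perrin, \emph{Courbes passant par $m$ points g\'en\'eraux de $\PP^3$}, M\'em. Soc. Math. France (N.S.) \textbf{28--29} (1987).
\bibitem{Si} C. Simpson, \emph{Moduli of representations of the fundamental group of a smooth projective variety I}, Publ. Math. IH\'ES \textbf{79} (1994), 47--129.
\bibitem{To} V. Tosatti, \emph{Orthogonality of divisorial Zariski decompositions for classes with volume zero}, Tohoku Math. J. \textbf{71} (2019), 1--8.
\bibitem{To2} V. Tosatti, \emph{Transcendental Morse inequality on K\"ahler manifolds}, arXiv:2608.30153.
\bibitem{WN} D. Witt Nystr\"om, \emph{Duality between the pseudoeffective and the movable cone on a projective manifold}, with an appendix by S. Boucksom, J. Amer. Math. Soc. \textbf{32} (2019), 675--689.
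\bibitem{Xi} J. Xiao, \emph{Characterizing volume via cone duality}, Math. Ann. \textbf{369} (2017), 1527--1555.
\end{thebibliography}

\end{document}
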